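\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Foc}{\mathcal{F}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Classification of complete proper Dupin hypersurfaces with constant mean curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a complete proper Dupin hypersurface of constant mean curvature immersed in a sphere is isoparametric. Nothing is assumed about the scalar curvature, the Lie curvatures or the number of principal curvatures. In particular Chern's conjecture holds for all proper Dupin hypersurfaces, including those with six principal curvatures.

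The result follows from a comparison theorem, which also covers every monotone Weingarten relation and gives a linear stability estimate. For the proof we carry a principal frame along the normal flow, where the principal curvatures become poles, and compare the poles on two flow lines lying on the same great circle.
\end{abstract}

\section{Introduction}

A connected hypersurface $x:M^n\to \Sp^{n+1}$, $n\ge 2$, immersed in the unit sphere with unit normal $\nu$ and shape operator $A$, is {\it proper Dupin} if the number $g$ of its distinct principal curvatures $\kappa_1>\cdots>\kappa_g$ is constant and
\begin{equation}\label{dupin}
d\kappa_j(v)=0 \quad \text{whenever } Av=\kappa_j v .
\end{equation}
It is {\it isoparametric} if all the $\kappa_j$ are constant. We write $H=\tr A$ for the mean curvature, and $\kappa_j=\cot\theta_j$ with $0<\theta_j<\pi$. Closed means compact without boundary.

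The two classes are close to each other. M\"unzner \cite{Mu} showed that an isoparametric hypersurface has $g\in\{1,2,3,4,6\}$, and such hypersurfaces are now classified; see \cite{CR,Ce2} for accounts. Thorbergsson \cite{Th} proved that a closed embedded proper Dupin hypersurface is taut and obeys the same restriction on $g$. For $g\le 3$ it is the image of an isoparametric hypersurface under a Lie sphere transformation \cite{CR,M1}. For $g=4,6$ this is false, by examples of Pinkall and Thorbergsson \cite{PT} and of Miyaoka and Ozawa \cite{MO}. In their examples the Lie curvatures, i.e. the cross ratios of the principal curvatures, are not constant.

Our concern is the constant mean curvature condition. Chern's conjecture, in its strong form, predicts that a closed minimal hypersurface of constant scalar curvature is isoparametric. It is open in general; see \cite{GLLY,HXZ} for recent work in dimension four. Miyaoka \cite{M3} studied it for closed embedded proper Dupin hypersurfaces. She proved that if $H$ is constant, then $M$ is isoparametric in each of the following cases:
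\begin{itemize}
\item $g=3$;
\item $g=4$, and the scalar curvature or the Lie curvature is constant;
\item $g=6$, and all the Lie curvatures are constant.
\end{itemize}
Cheng, Chen and Li \cite{CCL} have local rigidity theorems, some for Dupin hypersurfaces, in which further symmetric functions of the principal curvatures are constant. As far as we know, it has remained open whether constant $H$ alone is enough when $g=4$ or $6$. For $g=6$, Miyaoka's theorem does not apply even if the scalar curvature is constant too.

Our first result removes all the extra hypotheses, as well as embeddedness.

\begin{theorem}\label{cmc}
A complete proper Dupin hypersurface of constant mean curvature immersed in $\Sp^{n+1}$ is isoparametric.
\end{theorem}

By \cite{Mu}, such a hypersurface covers a closed embedded isoparametric one. By the Codazzi equation, (\ref{dupin}) is automatic for a principal curvature of constant multiplicity at least two. So we obtain a statement with no Dupin hypothesis, which for $g=2$ goes back to Otsuki \cite{Ot} in the minimal case.

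\begin{corollary}\label{mult}
A complete connected hypersurface of constant mean curvature in $\Sp^{n+1}$, whose principal curvatures have constant multiplicities, all at least two, is isoparametric.
\end{corollary}

Theorem \ref{cmc} is a special case of the next theorem, in which $\osc$ means maximum minus minimum over $M$.

\begin{theorem}\label{comp}
Let $M$ be a complete proper Dupin hypersurface immersed in $\Sp^{n+1}$.

\smallskip
{\rm (i)} If $M$ is not isoparametric, there are points $p,q\in M$ such that $\kappa_j(q)\ge\kappa_j(p)$ for all $j$, with strict inequality for some $j$.

\smallskip
{\rm (ii)} For every $j$ we have $\ \osc\theta_j\le \left(1+\frac1n\right)\osc H$.
\end{theorem}

By (i), $M$ is isoparametric as soon as some function of $\kappa_1,\dots,\kappa_g$ that is strictly increasing in each variable is constant on $M$. This applies to $\tr A^k$ for any one odd $k$. It also applies to $\tr\arctan A$, which is constant exactly when the Gauss map into the complex quadric is minimal \cite{Pa}.

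We give two further consequences. The first shows that no open piece of the examples of \cite{PT,MO} can be given constant mean curvature by a Lie sphere transformation.

\begin{theorem}\label{lie}
A closed proper Dupin hypersurface is Lie equivalent to an isoparametric hypersurface if and only if some nonempty open subset of it is Lie equivalent to a hypersurface of constant mean curvature in $\Sp^{n+1}$.
\end{theorem}

A submanifold of higher codimension is called proper Dupin if its tubes of small radius are.

\begin{theorem}\label{sub}
The image of a closed connected minimal proper Dupin submanifold of codimension at least two, immersed in $\Sp^{n+1}$, is a focal submanifold of an isoparametric hypersurface.
\end{theorem}

Parts of the proof resemble Kim's classification of gradient Ricci solitons with harmonic Weyl curvature \cite{Ki}. Kim translates an eigenframe along a unit gradient flow and rescales it so that it becomes parallel. The principal curvatures of the level sets all solve the same Riccati equation, so each is recorded by the position of a pole, and the field equations become statements about poles. He then joins the regions between critical levels by real analyticity and the Weierstrass preparation theorem.

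We work with the normal flow of $M$. There the poles are the numbers $\theta_j$ modulo $\pi$, and the refined frame passes smoothly through them. We deduce that between two consecutive poles the flow time is a single-valued $1$-Lipschitz function $u_j$ on the whole sphere. For embedded $M$ this is essentially a restatement of Thorbergsson's theorem \cite{Th} that a nondegenerate distance function has exactly $2g$ critical points. Our proof also covers immersions.

The new step is to compare the poles on two different flow lines. Let $\delta$ be the minimum of all the functions $u_{j+2}-u_j$. We show that consecutive poles are always at least $\delta/2$ apart. We also find two points $p,q$ whose flow lines differ only by the time shift $\delta$, and at these points
\[
\theta_{j}(q)\ \le\ \theta_{j-1}(p)+\frac{\delta}{2}\ \le\ \theta_{j}(p)\qquad\text{for all } j .
\]
Comparing principal curvatures at several points of a common normal geodesic is an idea of Miyaoka \cite{M1,M2,M3}. She uses a whole $2g$-gon of such points, and her extra hypotheses serve to produce it. We need only two points, and they always exist.

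Section 2 recalls known facts and reduces the complete case to the closed case. Section 3 sets up the refined frame field along the normal flow. Section 4 describes the flow time near a pole, and Section 5 joins these local descriptions into the functions $u_j$. Section 6 compares the poles. The theorems are proved in Section 7.

\section{Preliminaries}

Our sign convention is $d\nu=-dx\circ A$. A one-sided hypersurface is replaced by its two-sided double cover. Umbilical hypersurfaces are isoparametric, so we assume $g\ge2$. The multiplicity $m_j$ of $\kappa_j$ is constant, and we denote the eigendistribution by $D_j$. We extend the indices to all $j\in\Z$ by
\[
\theta_{j+g}=\theta_j+\pi,\qquad D_{j+g}=D_j,\qquad m_{j+g}=m_j .
\]
Then $\theta_j<\theta_{j+1}$ for all $j$, and $\theta_0<0<\theta_1$.

\begin{lemma}[Cecil, Chi and Jensen \cite{CCJ}]\label{alg}
A smooth connected proper Dupin hypersurface of $\Sp^{n+1}$ is real analytic. It lies in the zero set of a real polynomial which does not vanish identically on $\Sp^{n+1}$.
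\end{lemma}

The result is stated in \cite{CCJ} for Euclidean space. Stereographic projection of small pieces and the identity theorem give the form above. From now on $M$ carries the analytic structure in which $x$, $\nu$ and the $\theta_j$ are analytic.

\begin{lemma}\label{closed}
A complete proper Dupin hypersurface of $\Sp^{n+1}$ is a covering of a closed one, with the same normal and the same principal curvatures.
\end{lemma}

\begin{proof}
Let $Z$ be the zero set of the polynomial of Lemma \ref{alg} in the complexified sphere, with its reduced structure, and let $\rho:\tilde Z\to Z$ be the normalization. Both are affine varieties over $\R$ of pure dimension $n$. As $\rho$ is finite and $Z(\R)\subset\Sp^{n+1}$, the set $\tilde Z(\R)$ is compact. Let $R\subset \tilde Z(\R)$ be the semialgebraic set where $\tilde Z$ is nonsingular and $\rho$ is an immersion. It is an $n$-manifold, and we give it the metric induced by $\rho$.

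For $p\in M$, the complexified germ of the hypersurface at $p$ is a nonsingular analytic branch of $Z$ at $x(p)$, invariant under conjugation. The points of $\rho^{-1}(x(p))$ correspond to the branches, and $\rho$ is a local isomorphism onto each nonsingular branch. Hence $x$ lifts to a local isometry $M\to R$. Since $M$ is complete, this is a covering of a component $R_0$ of $R$, and $R_0$ is complete.

Suppose that $R_0$ is not closed in $\tilde Z(\R)$. The curve selection lemma \cite{BCR} gives a semialgebraic arc in $R_0$ converging to a point outside $R_0$. Its image under $\rho$ is a bounded semialgebraic arc, so it has finite length. This contradicts completeness. Thus $R_0$ is compact. The image of $M$ in the double cover of $R_0$ formed by its unit normals is the required closed hypersurface.
\end{proof}

{\it In Sections 3--6, $M$ is a closed connected proper Dupin hypersurface.} We denote the spherical distance by $d$. A ball is an open geodesic ball of radius less than $\pi/2$, and a geodesic is a unit speed geodesic $\R\to\Sp^{n+1}$ with its parametrization.

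\section{A refined frame field along the normal flow}

The normal flow of $M$ is
\[
\varphi(p,t)=x_t(p)=c_p(t)=\cos t\; x(p)+\sin t\;\nu(p),\qquad (p,t)\in M\times\R .
\]
Let $E_1,\dots,E_n$ be an orthonormal principal frame at $p$. If $E_a\in D_j$, the shape operator of $x_t$ has eigenvalue $-\zeta_j(t)$ on $E_a$, where
\[
\zeta_j(t)=-\cot(\theta_j(p)-t),\qquad \zeta_j'+\zeta_j^2=-1 .
\]
So the $\zeta_j$ differ only in the positions $\theta_j(p)+\pi\Z$ of their poles. As in \cite[Section 4]{Ki}, we translate the frame by the flow and rescale it:
\[
F_a(t)=e^{-\int_0^t\zeta_j}\,dx_t(E_a),\qquad \theta_0(p)<t<\theta_1(p).
\]
Since $dx_t(E_a)=(\cos t-\kappa_j\sin t)\,dx(E_a)$, the vector $F_a(t)=dx(E_a)\in\R^{n+2}$ is independent of $t$. Hence the refined frame $c_p',F_1,\dots,F_n$ extends through all the poles to a parallel orthonormal frame along $c_p$, and
\begin{equation}\label{frame}
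dx_t(E_a)=\frac{\sin(\theta_j(p)-t)}{\sin\theta_j(p)}\,F_a
\qquad (E_a\in D_j,\ t\in\R).
\end{equation}
Define the focal maps and the focal set by
\[
f_j(p)=c_p(\theta_j(p)),\qquad \Foc=\bigcup_{j\in\Z}f_j(M).
\]
As $f_{j+g}=-f_j$, the set $\Foc$ is compact and invariant under $y\mapsto-y$.

\begin{lemma}\label{focal}
{\rm (i)} If $t\ne\theta_j(p)$ for all $j$, then $\varphi$ is a local analytic diffeomorphism at $(p,t)$. The function $t\circ\varphi^{-1}$ has gradient $c_p'(t)$ at $c_p(t)$.

{\rm (ii)} The map $f_j$ has constant rank $n-m_j$, with $\ker df_j=D_j$. Both $f_j$ and $\theta_j$ are constant on each leaf of $D_j$.

{\rm (iii)} For $v\in T_pM$ we have $df_j(v)\cdot c_p'(\theta_j(p))=d\theta_j(v)$. If $v\notin D_j$, then $|df_j(v)|^2>d\theta_j(v)^2$.
\end{lemma}

\begin{proof}
Part (i) is immediate from (\ref{frame}). Next,
\[
df_j(v)=d\theta_j(v)\,c_p'(t)+dx_t(v)\qquad\text{at } t=\theta_j(p).
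\]
By (\ref{frame}) the two terms are orthogonal, and the second vanishes exactly for $v\in D_j$. By (\ref{dupin}) the first also vanishes for $v\in D_j$. This gives (ii) and (iii).
\end{proof}

\begin{lemma}\label{thin}
For every ball $B$, the set $B\setminus\Foc$ is connected and dense in $B$. A continuous function on $\Sp^{n+1}$ which is smooth with unit gradient off $\Foc$ is $1$-Lipschitz.
\end{lemma}

\begin{proof}
By Lemma \ref{focal} (ii), $\Foc$ is contained in finitely many submanifolds of dimension at most $n-1$. So for $y\notin\Foc$, the great circles through $y$ that meet $\Foc$ fill a set of measure zero. Hence almost every point is joined to $y$ by a minimizing segment missing $\Foc$. Both assertions follow.
\end{proof}

\section{The flow time near a pole}

For $j\in\Z$ consider the region between two consecutive poles,
\[
S_j=\{(p,t)\in M\times\R\ |\ \theta_j(p)\le t\le\theta_{j+1}(p)\}.
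\]
It is compact and connected, and $\varphi$ maps its boundary into $\Foc$. We call a function on an open subset of $\Sp^{n+1}$ {\it admissible} if it is continuous, and real analytic off $\Foc$. Lemma \ref{thin} and the identity theorem give:
\begin{equation}\label{ident}
\begin{minipage}{0.8\textwidth}
two admissible functions on a ball which agree on a nonempty open subset agree on the whole ball.
\end{minipage}
\end{equation}

\begin{lemma}\label{local}
For every $z\in S_j$ there is an admissible function $u$ on a ball about $\varphi(z)$ such that $u(\varphi(q,t))=t$ for all $(q,t)\in S_j$ near $z$. The germ of $u$ at $\varphi(z)$ is unique.
\end{lemma}

\begin{proof}
By Lemma \ref{focal} (i), the image under $\varphi$ of any neighborhood of $z$ in $S_j$ contains a nonempty open set. So uniqueness follows from (\ref{ident}). If $z$ is an interior point, take $u=t\circ\varphi^{-1}$.

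Now let $z=(p,t_0)$ with $t_0=\theta_i(p)$, where $i=j$ or $i=j+1$, and put $y_0=f_i(p)$. By Lemma \ref{focal} (ii) there are analytic coordinates $(a,b)\in\R^{n-m_i}\times\R^{m_i}$ centered at $p$ in which $f_i=f(a)$ and $\theta_i=\tau(a)$ depend only on $a$. Put
\[
G(a,y,t)=f(a)\cdot y-\cos(t-\tau(a)).
\]
We have
\[
G(a,y_0,t_0)=-\tfrac12\big(|df_0(a)|^2-d\tau_0(a)^2\big)+O(|a|^3),
\]
where $df_0$ and $d\tau_0$ are the differentials at $a=0$. The quadratic term is negative definite by Lemma \ref{focal} (iii). So for $(y,t)$ near $(y_0,t_0)$, the function $G(\cdot,y,t)$ has a unique critical point $a(y,t)$ in a fixed small neighborhood of $0$. It is the maximum point there, and it depends analytically on $(y,t)$. Set $\Gamma(y,t)=G(a(y,t),y,t)$. Then
\begin{equation}\label{gt}
\partial_t\Gamma(y,t)=\sin\big(t-\tau(a(y,t))\big).
\end{equation}

We have $\Gamma(y_0,t_0)=0$ and $\Gamma(y_0,t)\ge G(0,y_0,t)=1-\cos(t-t_0)$. Thus $\Gamma(y_0,\cdot)$ vanishes to order exactly two at $t_0$. By the Weierstrass preparation theorem \cite{KP}, for $y$ in a small ball $B$ about $y_0$ and $t$ near $t_0$,
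\begin{equation}\label{wei}
\Gamma(y,t)=\Psi(y,t)\,\big((t-\alpha(y))^2-\beta(y)\big).
\end{equation}
Here $\Psi>0$, $\alpha$ and $\beta$ are analytic, $\alpha(y_0)=t_0$ and $\beta(y_0)=0$.

Suppose that $\beta(y)=0$. Then $\Gamma=\partial_t\Gamma=0$ at $(y,t)$ with $t=\alpha(y)$. Writing $a=a(y,t)$, we get $t=\tau(a)$ from (\ref{gt}), and then $f(a)\cdot y=1$. So $y=f(a)\in\Foc$. Therefore $\beta$ has no zero in $B\setminus\Foc$.

Next let $(q,t)\in S_j$ be close to $z$, let $(a,b)$ be the coordinates of $q$, and put $s=t-\tau(a)$. Then
\[
y:=\varphi(q,t)=\cos s\;f(a)+\sin s\;c_q'(\theta_i(q)).
\]
So $G(a,y,t)=0$. By Lemma \ref{focal} (iii), the differential of $G(\cdot,y,t)$ at $a$ is $df\cdot y-\sin s\,d\tau=0$. Hence $a=a(y,t)$ and $\Gamma(y,t)=0$. From (\ref{gt}) and (\ref{wei}) we obtain
\begin{equation}\label{root}
(t-\alpha(y))^2=\beta(y),\qquad 2\Psi(y,t)\,(t-\alpha(y))=\sin s .
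\end{equation}
These points $y$ fill a set with nonempty interior, and $B\setminus\Foc$ is connected. So $\beta>0$ on $B\setminus\Foc$, and $\alpha\pm\sqrt\beta$ are admissible on $B$. Finally, $s\ge0$ if $i=j$ and $s\le 0$ if $i=j+1$. By (\ref{root}), we may take $u=\alpha+\sqrt\beta$ in the first case and $u=\alpha-\sqrt\beta$ in the second.
\end{proof}

\section{Global time functions}

\begin{prop}\label{global}
For each $j\in\Z$ we have $\varphi(S_j)=\Sp^{n+1}$, and there is a unique function $u_j:\Sp^{n+1}\to\R$ such that
\begin{equation}\label{time}
u_j(c_p(t))=t\qquad\text{whenever }\ \theta_j(p)\le t\le\theta_{j+1}(p).
\end{equation}
It is $1$-Lipschitz, and $u_{j+2g}=u_j+2\pi$.
\end{prop}

\begin{proof}
Let $\mathcal G$ be the space of germs of admissible functions. Its topology has as a basis the sets $\{u_y\ |\ y\in B\}$, where $u$ is admissible on a ball $B$ and $u_y$ is its germ at $y$. The projection $\mathcal G\to\Sp^{n+1}$ is a local homeomorphism, and $\mathcal G$ is Hausdorff by (\ref{ident}).

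Lemma \ref{local} assigns a germ $\sigma(z)$ at $\varphi(z)$ to each $z\in S_j$. If $u$ represents $\sigma(z)$, then $\sigma(z')=u_{\varphi(z')}$ for $z'$ near $z$, so $\sigma$ is continuous. Thus $X=\sigma(S_j)$ is compact and connected. In particular it is closed in $\mathcal G$.

We claim that $X$ is open. Let $u$ represent $\sigma(z)$ on a ball $B$, and set
\[
B'=\{y\in B\setminus\Foc\ |\ u_y\in X\}.
\]
This set is closed in $B\setminus\Foc$ because $X$ is closed. It is nonempty, because $\varphi$ is a local diffeomorphism at the interior points of $S_j$ near $z$. It is open, because if $u_y=\sigma(z')$ with $y\notin\Foc$, then $z'$ is an interior point and $\varphi$ is a local diffeomorphism at $z'$. By Lemma \ref{thin}, $B'=B\setminus\Foc$. This set is dense in $B$ and $X$ is closed, so $u_y\in X$ for all $y\in B$. The claim is proved.

Now $X\to\Sp^{n+1}$ is a local homeomorphism from a compact connected Hausdorff space. It is therefore a covering, and since the sphere is simply connected it is a homeomorphism. Hence $\varphi(S_j)=\Sp^{n+1}$, and the germs in $X$ are those of a single admissible function $u_j$. This function satisfies (\ref{time}), which determines it.

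By Lemma \ref{focal} (i), $u_j$ has unit gradient off $\Foc$, so it is $1$-Lipschitz by Lemma \ref{thin}. The last assertion follows from $\theta_{j+2g}=\theta_j+2\pi$.
\end{proof}

We say that a geodesic $c$ is {\it calibrated by $u_j$} on an interval $I$ if $u_j(c(t))=t$ for all $t\in I$. By the Lipschitz bound, it suffices to check this at the endpoints of a compact interval $I$. Part (i) of the next lemma is a standard property of $1$-Lipschitz functions.

\begin{lemma}\label{ray}
{\rm (i)} Let $a<t<b$. Suppose that $c$ is calibrated by $u_j$ on $[a,t]$, that $\tilde c$ is calibrated by $u_j$ on $[t,b]$, and that $c(t)=\tilde c(t)$. Then $c=\tilde c$.

{\rm (ii)} If $c$ is calibrated by $u_j$ on an interval of positive length, then $c=c_p$ for some $p\in M$.
\end{lemma}

\begin{proof}
For small $s>0$ we have
\[
d\big(c(t-s),\tilde c(t+s)\big)\ \ge\ u_j(\tilde c(t+s))-u_j(c(t-s))=2s .
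\]
So the broken geodesic through $c(t)$ is minimizing and has no corner. This proves (i).

For (ii), take an interior point $t$ of the interval. By Proposition \ref{global} there is $p$ with $(p,t)\in S_j$ and $c_p(t)=c(t)$. The geodesic $c_p$ is calibrated by $u_j$ on at least one side of $t$, so (i) applies.
\end{proof}

\begin{lemma}\label{order}
Let $(p,t)\in S_j$ and $y=c_p(t)$. Then
\[
u_{j-1}(y)\le t\le u_{j+1}(y).
\]
Equality on the left forces $t=\theta_j(p)$, and equality on the right forces $t=\theta_{j+1}(p)$. Consequently $u_{j-1}<u_{j+1}$ everywhere.
\end{lemma}

\begin{proof}
Put $b=\theta_{j+1}(p)$. Since $u_{j+1}(c_p(b))=b$, the Lipschitz bound gives $u_{j+1}(y)\ge b-(b-t)=t$.

Suppose that equality holds and $t<b$. Then $c_p$ is calibrated by $u_{j+1}$ on $[t,b]$. Let $q$ lie on the leaf of $D_{j+1}$ through $p$. By Lemma \ref{focal} (ii), $\theta_{j+1}(q)=b$ and $c_q(b)=c_p(b)$. Moreover $c_q$ is calibrated by $u_{j+1}$ on $[b,\theta_{j+2}(q)]$. Lemma \ref{ray} (i) gives $c_q=c_p$, so $x(q)=x(p)$. Thus $x$ is constant on the leaf, which is impossible for an immersion.

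The left inequality is treated in the same way, using $\theta_j(p)$ and the leaf of $D_j$. The two equalities cannot hold together, and every $y$ lies in $\varphi(S_j)$. This gives the last assertion.
\end{proof}

\section{Comparison of the poles on two flow lines}

Define
\begin{equation}\label{delta}
\delta=\min\{\,u_{j+2}(y)-u_j(y)\ |\ j\in\Z,\ y\in\Sp^{n+1}\}.
\end{equation}
The minimum is attained, since $u_{j+2g}=u_j+2\pi$. It is positive by Lemma \ref{order}.

\begin{lemma}\label{gap}
For all $p\in M$ and $j\in\Z$ we have $\ \theta_{j+1}(p)-\theta_j(p)\ge\delta/2$.
\end{lemma}

\begin{proof}
Put $a=\theta_j(p)$ and $b=\theta_{j+1}(p)$. By (\ref{time}), $u_{j-1}(c_p(a))=a$ and $u_{j+1}(c_p(b))=b$. Hence
\[
\delta\le u_{j+1}(c_p(a))-u_{j-1}(c_p(a))\le b+(b-a)-a=2(b-a). \qedhere
\]
\end{proof}

\begin{lemma}\label{pair}
There are points $p,q\in M$ such that $c_q(t)=c_p(t-\delta)$ for all $t\in\R$.
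\end{lemma}

\begin{proof}
Let the minimum in (\ref{delta}) be attained at $(i,y)$, and put $t=u_i(y)$. By Proposition \ref{global} we can choose $p_1,q_1\in M$ with
\[
(p_1,t)\in S_i,\qquad (q_1,t+\delta)\in S_{i+2},\qquad c_{p_1}(t)=y=c_{q_1}(t+\delta).
\]

Suppose first that $t<\theta_{i+1}(p_1)$. For $t\le s\le\theta_{i+1}(p_1)$, the definition of $\delta$ and the Lipschitz bound give
\[
s+\delta=u_i(c_{p_1}(s))+\delta\le u_{i+2}(c_{p_1}(s))\le u_{i+2}(y)+(s-t)=s+\delta .
\]
So the geodesic $s\mapsto c_{p_1}(s-\delta)$ is calibrated by $u_{i+2}$ on an interval of positive length. By Lemma \ref{ray} (ii) it equals $c_q$ for some $q$, and we take $p=p_1$.

Suppose next that $t+\delta>\theta_{i+2}(q_1)$. For $\theta_{i+2}(q_1)\le s\le t+\delta$ we have
\[
s-\delta=u_{i+2}(c_{q_1}(s))-\delta\ge u_i(c_{q_1}(s))\ge u_i(y)-(t+\delta-s)=s-\delta .
\]
So $s\mapsto c_{q_1}(s+\delta)$ is calibrated by $u_i$ on an interval of positive length. It equals $c_p$ for some $p$, and we take $q=q_1$.

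In the remaining case $t=\theta_{i+1}(p_1)$ and $t+\delta=\theta_{i+2}(q_1)$. Then both $(p_1,t)$ and $(q_1,t+\delta)$ lie in $S_{i+1}$. This gives $t=u_{i+1}(y)=t+\delta$, contradicting $\delta>0$.
\end{proof}

\begin{lemma}\label{shift}
For the points of Lemma \ref{pair} and every $j\in\Z$,
\[
\theta_{j+1}(q)\le\theta_j(p)+\delta/2 .
\]
\end{lemma}

\begin{proof}
Both $(p,\theta_j(p))$ and $(q,\theta_{j+1}(q))$ lie in $S_j$. Therefore
\[
u_j\big(c_p(\theta_j(p))\big)=\theta_j(p),\qquad
u_j\big(c_p(\theta_{j+1}(q)-\delta)\big)=\theta_{j+1}(q).
\]
Put $L=\theta_{j+1}(q)-\theta_j(p)$. The two points of $c_p$ are at distance at most $|L-\delta|$, so $|L|\le|L-\delta|$. As $\delta>0$, this means $L\le\delta/2$.
\end{proof}

We collect the results of this section in terms of $\varepsilon=\pi-g\delta/2$.

\begin{prop}\label{key}
Let $M$ be a closed connected proper Dupin hypersurface immersed in $\Sp^{n+1}$. Then $\varepsilon\ge0$, and the following hold.

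{\rm (i)} For $1\le j<k\le g$, at every point of $M$,
\[
(k-j)\frac\delta2\ \le\ \theta_k-\theta_j\ \le\ (k-j)\frac\delta2+\varepsilon .
\]

{\rm (ii)} There are $p,q\in M$ such that $\theta_j(q)\le\theta_j(p)$ for all $j$, and
\[
\sum_{j=1}^g\big(\theta_j(p)-\theta_j(q)\big)\ge\varepsilon .
\]
\end{prop}

\begin{proof}
At any point, the $g$ numbers $\theta_j-\theta_{j-1}-\delta/2$, $1\le j\le g$, are nonnegative by Lemma \ref{gap}. Their sum is $\varepsilon$, because $\theta_g-\theta_0=\pi$. This gives $\varepsilon\ge 0$ and (i). For the points of Lemma \ref{pair}, Lemma \ref{shift} gives
\[
\theta_j(p)-\theta_j(q)\ \ge\ \theta_j(p)-\theta_{j-1}(p)-\delta/2\ \ge\ 0 .
\]
Summing over $1\le j\le g$ proves (ii).
\end{proof}

\section{Dupin hypersurfaces with constant mean curvature}

\noindent{\bf Proof of Theorem \ref{comp}:}
By Lemma \ref{closed} we may assume that $M$ is closed. Let $p,q$ be as in Proposition \ref{key} (ii).

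If $\varepsilon>0$, these points have the property stated in (i), since $\cot$ is strictly decreasing on $(0,\pi)$. If $\varepsilon=0$, Proposition \ref{key} (i) shows that each $\theta_j-\theta_1$ is constant. Then $d\theta_1=d\theta_j$ vanishes on $D_j$ for every $j$, by (\ref{dupin}). So $d\theta_1=0$ and $M$ is isoparametric. This proves (i).

For (ii), recall that $H=\sum_{j=1}^g m_j\cot\theta_j$ and that $\cot'\le-1$ on $(0,\pi)$. Hence
\begin{equation}\label{eps}
\osc H\ \ge\ H(q)-H(p)\ \ge\ \sum_{j=1}^g m_j\big(\theta_j(p)-\theta_j(q)\big)\ \ge\ \varepsilon .
\end{equation}
Fix $j$, put $\omega=\osc\theta_j$, and choose $p_1,p_2$ with $\theta_j(p_1)-\theta_j(p_2)=\omega$. By Proposition \ref{key} (i),
\[
\theta_k(p_1)-\theta_k(p_2)\ge \omega-\varepsilon\qquad\text{for all } k .
\]
If $\omega>\varepsilon$, it follows that $H(p_2)-H(p_1)\ge n(\omega-\varepsilon)$. In either case $\omega\le\varepsilon+\frac1n\osc H$. Together with (\ref{eps}) this proves (ii). \qed

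\bigskip
\noindent{\bf Proof of Theorem \ref{cmc} and Corollary \ref{mult}:}
If $H$ is constant, every $\theta_j$ is constant by Theorem \ref{comp} (ii). Under the hypothesis of the corollary, the Codazzi equation gives (\ref{dupin}), so the theorem applies. \qed

\bigskip
For the next proof we use the following facts from Lie sphere geometry \cite{Pi,Ce1}. A Lie sphere transformation acts analytically on the unit tangent bundle of $\Sp^{n+1}$, and takes $(x,\nu)$ to a Legendre immersion $(\tilde x,\tilde\nu)$ of $M$. It takes curvature spheres to curvature spheres, and preserves their multiplicities and the Dupin condition. The signed radii $\tilde\theta_1,\dots,\tilde\theta_g:M\to\R/\pi\Z$ of the new curvature spheres are analytic and pairwise distinct at each point. The map $\tilde x$ is an immersion exactly where no $\tilde\theta_j$ vanishes, and there its principal curvatures are the $\cot\tilde\theta_j$.

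\medskip
\noindent{\bf Proof of Theorem \ref{lie}:}
One direction is trivial. For the other, suppose that $\tilde x$ is an immersion of constant mean curvature $H_0$ on a nonempty open subset of $M$. On that subset,
\[
\sum_{j=1}^g m_j\cos\tilde\theta_j\prod_{k\ne j}\sin\tilde\theta_k=H_0\prod_{k=1}^g\sin\tilde\theta_k .
\]
This equation does not depend on the choice of real lifts of the $\tilde\theta_k$. By analyticity it holds on all of $M$.

If $\sin\tilde\theta_j=0$ at some point, the equation gives $\sin\tilde\theta_k=0$ there for some $k\ne j$. This is impossible, since the $\tilde\theta_k$ are distinct modulo $\pi$. So $\tilde x$ is an immersion of the closed manifold $M$. It is proper Dupin with mean curvature $H_0$, hence isoparametric by Theorem \ref{cmc}. \qed

\bigskip
\noindent{\bf Proof of Theorem \ref{sub}:}
Let $y:V\to\Sp^{n+1}$ be the submanifold and $M$ its unit normal bundle, which is closed and connected. For small $r>0$ the tube
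\[
x=\cos r\;y+\sin r\;\xi,\qquad \nu=-\sin r\;y+\cos r\;\xi\qquad(\xi\in M)
\]
is a proper Dupin hypersurface. By the tube formula \cite{CR}, $\theta_g=\pi-r$ is constant, and the eigenvalues of the shape operator $A_\xi$ of $V$ are the numbers $\cot(\theta_j(\xi)+r)$, $j<g$, with multiplicities $m_j$. Since $V$ is minimal,
\[
\sum_{j=1}^{g-1}m_j\cot(\theta_j+r)=0\quad\text{on } M .
\]
The left side is strictly decreasing in each of $\theta_1,\dots,\theta_{g-1}\in(0,\pi-r)$. So there can be no pair of points as in Theorem \ref{comp} (i), and the tube is isoparametric. Finally $y(V)=f_0(M)$ is one of its focal submanifolds. \qed

\begin{remark}
Completeness cannot be omitted from Theorem \ref{cmc}. If $w$ is the minimal Clifford torus in $\Sp^3$, the suspension $(\cos s\;w,\ \sin s)$, $|s|<\pi/2$, is a minimal proper Dupin hypersurface of $\Sp^4$ with principal curvatures $\pm1/\cos s$ and $0$. Nor can (\ref{dupin}) be omitted, as Otsuki's closed minimal hypersurfaces with two principal curvatures show \cite{Ot}.
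\end{remark}

\begin{remark}
If the number of distinct principal curvatures is allowed to vary, Theorem \ref{sub} fails. The product of three circles of radius $1/\sqrt3$ in $\Sp^5$ is minimal and Dupin, but the eigenvalues of its shape operators $A_\xi$ vary with the unit normal $\xi$. Its tubes violate Theorem \ref{comp} (i). We do not know whether Theorem \ref{cmc} remains true for closed Dupin hypersurfaces that are not proper.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BCR} J. Bochnak, M. Coste and M.-F. Roy, {\it Real Algebraic Geometry}, Springer, 1998.

\bibitem{Ce1} T. E. Cecil, {\it Lie Sphere Geometry}, 2nd ed., Springer, 2008.

\bibitem{Ce2} T. E. Cecil, Compact Dupin hypersurfaces, arXiv:2101.05316.

\bibitem{CCJ} T. E. Cecil, Q.-S. Chi and G. R. Jensen, On Kuiper's question whether taut submanifolds are algebraic, Pacific J. Math. 234 (2008), 229--247.

\bibitem{CR} T. E. Cecil and P. J. Ryan, {\it Geometry of Hypersurfaces}, Springer, 2015.

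\bibitem{CCL} X. Cheng, Y. Chen and T. Li, Local rigidity of constant mean curvature hypersurfaces in space forms (II), arXiv:2609.13949.

\bibitem{GLLY} J. Ge, T. Liu, K. Luo and W. Yan, Rigidity of closed minimal hypersurfaces in $\Sp^5$, arXiv:2606.29246.

\bibitem{HXZ} C. He, H. Xu and E. Zhao, Classification of closed minimal hypersurfaces with constant scalar curvature in $\Sp^5$, arXiv:2603.01181.

\bibitem{Ki} J. Kim, Classification of gradient Ricci solitons with harmonic Weyl curvature, arXiv preprint, 2023.

\bibitem{KP} S. G. Krantz and H. R. Parks, {\it A Primer of Real Analytic Functions}, 2nd ed., Birkh\"auser, 2002.

\bibitem{M1} R. Miyaoka, Compact Dupin hypersurfaces with three principal curvatures, Math. Z. 187 (1984), 433--452.

\bibitem{M2} R. Miyaoka, Dupin hypersurfaces and a Lie invariant, Kodai Math. J. 12 (1989), 228--256.

\bibitem{M3} R. Miyaoka, Chern's conjecture in the Dupin case, arXiv:2504.02621.

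\bibitem{MO} R. Miyaoka and T. Ozawa, Construction of taut embeddings and Cecil--Ryan conjecture, in {\it Geometry of Manifolds}, Academic Press, 1989, 181--189.

\bibitem{Mu} H. F. M\"unzner, Isoparametrische Hyperfl\"achen in Sph\"aren I, II, Math. Ann. 251 (1980), 57--71; 256 (1981), 215--232.

\bibitem{Ot} T. Otsuki, Minimal hypersurfaces in a Riemannian manifold of constant curvature, Amer. J. Math. 92 (1970), 145--173.

\bibitem{Pa} B. Palmer, Hamiltonian minimality and Hamiltonian stability of Gauss maps, Differential Geom. Appl. 7 (1997), 51--58.

\bibitem{Pi} U. Pinkall, Dupin hypersurfaces, Math. Ann. 270 (1985), 427--440.

\bibitem{PT} U. Pinkall and G. Thorbergsson, Deformations of Dupin hypersurfaces, Proc. Amer. Math. Soc. 107 (1989), 1037--1043.

\bibitem{Th} G. Thorbergsson, Dupin hypersurfaces, Bull. London Math. Soc. 15 (1983), 493--498.

\end{thebibliography}

\end{document}
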